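\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb H^n}
\newcommand{\dv}{\operatorname{div}_u}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bC}{\mathbf C}

\title{A fourth-order Liouville theorem on the Heisenberg group and an Obata-type theorem on the CR sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns positive solutions of
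\[(\Delta_b^2+\partial_t^2)u=(n^2-1)^2u^q\]
on the Heisenberg group \(\HH\), \(n\geqslant2\), where the operator is the CR-covariant square of the sub-Laplacian. We prove that there is no solution for \(1<q<\frac{n+3}{n-1}\), and that for \(q=\frac{n+3}{n-1}\) every solution of finite energy is a standard bubble. No symmetry or minimality is assumed. The proof combines a differential identity for invariant tensors with a matrix estimate of second derivatives. The estimate yields a Hardy-type inequality, which takes the place of the maximum principle. As an application, we classify the contact forms of constant fourth-order Q-curvature on the CR sphere and its quotients.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let \(\HH=\mathbb C^n\times\mathbb R\), \(n\geqslant2\), be the Heisenberg group, with the product \((z,t)(z',t')=(z+z',t+t'+2\im z\cdot\bar z')\) and the Lebesgue measure. For \(\xi=(z,t)\) put
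\[\Phi(\xi)=|z|^2-it,\qquad|\xi|=|\Phi(\xi)|^{\frac12},\qquad B_R=\{|\xi|<R\},\]
so that \(|B_R|=|B_1|R^{2n+2}\). The left-invariant horizontal fields and the sub-Laplacian are
\[Z_\alpha=\partial_{z_\alpha}+i\bar z_\alpha\partial_t,\qquad Z_{\bar\alpha}=\partial_{\bar z_\alpha}-iz_\alpha\partial_t,\qquad\Delta_b=\frac12\sum_{\alpha=1}^n(Z_\alpha Z_{\bar\alpha}+Z_{\bar\alpha}Z_\alpha).\]
The CR-covariant operator of order four is \(P=\Delta_b^2+\partial_t^2=(\Delta_b-i\partial_t)(\Delta_b+i\partial_t)\); see \cite{Gra84,GG05,BFM13}.

Our subject is the equation
\begin{equation}\label{eq}
Pu=(n^2-1)^2u^q,\quad u>0\quad\text{in }\HH,
\end{equation}
whose critical exponent is \(q_*=\frac{n+3}{n-1}\). Solutions are taken to be smooth. For \(C^4\) solutions this is automatic, by the estimates of Folland-Stein \cite{FS74}. The main result is the following.

\begin{theorem}\label{thm:main}
Let \(n\geqslant2\).
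\begin{enumerate}
\item[(i)] If \(1<q<q_*\), then \eqref{eq} has no solution.
\item[(ii)] If \(q=q_*\) and \(u\) is a solution of \eqref{eq} with
\begin{equation}\label{cond}
\liminf_{R\to\infty}R^{-2}\int_{B_R}u^{\frac{2n+2}{n-1}}=0,
\end{equation}
then there are \(b\in\mathbb C^n\) and \(\lambda\in\mathbb C\) with \(\re\lambda>\frac14|b|^2\) such that
\begin{equation}\label{sol}
u(z,t)=\frac{(\re\lambda-\frac14|b|^2)^{\frac{n-1}2}}{\big||z|^2-it+b\cdot z+\lambda\big|^{n-1}}.
\end{equation}
Conversely, all the functions \eqref{sol} solve \eqref{eq} with \(q=q_*\).
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) needs no condition at infinity, and its upper bound on \(q\) is sharp by (ii). Condition \eqref{cond} holds for all solutions of finite energy, that is, for \(u\in L^{\frac{2n+2}{n-1}}(\HH)\). By Lemma \ref{lem:int} and a dyadic decomposition, it also holds if \(u=o(|\xi|^{3-n})\) at infinity. In particular it holds for all bounded solutions on \(\mathbb H^2\).
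\end{remark}

The critical equation has a geometric meaning. On a strictly pseudoconvex CR manifold of dimension \(2n+1\) with contact form \(\theta\), Gover-Graham \cite{GG05} constructed a formally self-adjoint fourth-order operator \(P_\theta\) such that
\begin{equation}\label{covariance}
P_{v^{2/(n-1)}\theta}\,\psi=v^{-\frac{n+3}{n-1}}P_\theta(v\psi)\quad\text{for }v>0.
\end{equation}
We normalize it to equal \(P\) for the standard contact form \(\Theta\) of \(\HH\), and we call \(\mathrm Q_\theta=P_\theta1\) the fourth-order Q-curvature of \(\theta\). Theorem \ref{thm:main} gives the following analogue of the theorems of Obata and Jerison-Lee.

\begin{theorem}\label{thm:sphere}
Let \(n\geqslant2\), and let \(\theta_c\) be the standard contact form of the CR sphere \(\mathbb S^{2n+1}\). A smooth contact form \(\theta=v^{\frac2{n-1}}\theta_c\) has constant \(\mathrm Q_\theta\) if and only if it is a constant multiple of the pullback of \(\theta_c\) by a CR automorphism. If moreover \(\theta\) is invariant under a nontrivial subgroup of \(U(n+1)\) acting freely on \(\mathbb S^{2n+1}\), then \(v\) is constant.
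\end{theorem}

We do not remove \eqref{cond}, but we expect it to be unnecessary.

\begin{conjecture}
For \(n\geqslant2\) and \(q=q_*\), every solution of \eqref{eq} is given by \eqref{sol}.
\end{conjecture}

We first recall the second-order theory. In Euclidean space, the subcritical Liouville theorem is due to Gidas-Spruck \cite{GS81}, and the critical classification to Caffarelli-Gidas-Spruck \cite{CGS89}. On closed Einstein manifolds the corresponding rigidity is Obata's theorem \cite{Oba71}. On the Heisenberg group the following result was obtained from differential identities.

\begin{theorem}[\cite{JL88,MO23}]
The equation \(-\Delta_bu=n^2u^q\) has no positive solution in \(\HH\) if \(1<q<\frac{n+2}n\). If \(q=\frac{n+2}n\), every positive solution in \(L^{2+\frac2n}(\HH)\) has the form \(C\big||z|^2-it+b\cdot z+\lambda\big|^{-n}\).
\end{theorem}

The integrability assumption was removed for \(n=1\), and weakened for \(n\geqslant2\), by Catino-Li-Monticelli-Roncoroni \cite{CLMR23} and Flynn-V\'etois \cite{FV23}. Ma-Ou-Wu \cite{MOW25} explained the Jerison-Lee identity by the method of invariant tensors.

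For equations of higher order in Euclidean space, Lin \cite{Lin98} and Wei-Xu \cite{WX99} proved the analogous theorems by moving planes. V\'etois \cite{Vet24} found an Obata-type identity for the fourth-order Q-curvature on Einstein manifolds. Case \cite{Cas24} simplified it, and Lin-Wu \cite{LW26} treated the sixth order. Ma-Wu-Zhou \cite{MWZ25} reached manifolds with a lower Ricci bound by combining invariant tensors with a pointwise estimate of second derivatives. Their scheme was used on noncompact manifolds in \cite{MWW25,LWZ26}. In the CR setting, the minimizers of the associated Sobolev quotient are known.

\begin{theorem}[\cite{FL12}]
The extremals of the sharp inequality \(\int_{\HH}uPu\geqslant S\|u\|_{L^{(2n+2)/(n-1)}}^2\) are the constant multiples of the functions \eqref{sol}.
\end{theorem}

The proof of Frank and Lieb uses the second variation, so it does not apply to other solutions. Moving planes also meet an obstruction. The reflection \((z,t)\mapsto(\bar z,-t)\) works for cylindrically symmetric functions \cite{BP99}, but the comparison of kernels on which the method rests is false in general. Indeed, the points \((ie_1,\varepsilon)\) and \((-ie_1,\varepsilon)\) of \(\{t>0\}\) are at distance \(2\), while the first is at distance \(\sqrt{2\varepsilon}\) from the reflection of the second. Prajapat-Varghese \cite{PV25} have nevertheless stated nonexistence and classification results for the associated integral equations of all orders, using moving planes. In view of this obstruction we have not been able to confirm that argument, and we make no use of it. Apart from that claim, we know of no result of order higher than two that covers the full subcritical range or the non-minimizing critical solutions.

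Our proof follows the two-step scheme of \cite{MWZ25}: a pointwise estimate of second derivatives makes a differential identity for invariant tensors positive. Two things change in the CR setting. First, the Riemannian estimate comes from the maximum principle for the scalar curvature \cite{GM15,Vet24,MWZ25}. Here the equation for the Webster curvature contains an additional fourth-order torsion term, so we derive the estimate from the fundamental solution instead. This gives a bound on the whole Webster Ricci tensor. Second, the identity contains a term without a sign. We control it by a Hardy-type inequality, in which a cubic identity for the traceless Ricci tensor absorbs the torsion term. The matrix estimate is exactly what this absorption requires.

Subscripts denote derivatives: \(f_\alpha=Z_\alpha f\), \(f_{\alpha\bar\beta}=Z_{\bar\beta}Z_\alpha f\) and \(f_0=\partial_tf\). Derivatives of tensors follow a comma, and repeated indices are summed. The only nontrivial commutator is \(f_{\alpha\bar\beta}-f_{\bar\beta\alpha}=2i\delta_{\alpha\beta}f_0\). For vectors in \(\mathbb C^n\) we write \(\partial f=(f_\alpha)\), \(\langle V,W\rangle=V_\alpha\overline{W_\alpha}\) and, from Section \ref{sec:estimate} on, \(V\cdot W=\re\langle V,W\rangle\); the expression \(b\cdot z\) always means \(b_\alpha z_\alpha\). We abbreviate
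\[\nu=n^2-1,\qquad c=(n-1)(n+1)^2.\]
The constants \(C\) and \(c_0\) are positive and do not depend on \(R\). We fix smooth cutoff functions \(0\leqslant\zeta\leqslant1\), equal to \(1\) on \(B_R\) and supported in \(B_{2R}\), whose horizontal derivatives of order \(k\leqslant4\) are bounded by \(CR^{-k}\).

Section \ref{sec:estimate} contains the matrix estimate. Section \ref{sec:identity} contains the invariant tensors, the Hardy-type inequality and the differential identity. Theorems \ref{thm:main} and \ref{thm:sphere} are proved in Sections \ref{sec:proof} and \ref{sec:sphere}.

\section{A matrix estimate of the second order derivatives}\label{sec:estimate}

In this section \(u\) is a solution of \eqref{eq} with \(q>1\). Write \(u=\mathrm e^{(n-1)f}\) and set
\[a=\partial f,\qquad p=|a|^2,\qquad h=-\frac1nf_{\alpha\bar\alpha},\qquad x=\re h,\qquad s=x-p,\]
\[E_{\alpha\bar\beta}=f_{\alpha\bar\beta}+h\delta_{\alpha\beta}.\]
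Then \(h=p+s-if_0\), and the matrix \(\bE=(E_{\alpha\bar\beta})\) is Hermitian and traceless. Up to constants, \(\mathrm e^{-2f}s\) is the Webster scalar curvature of \(\mathrm e^{2f}\Theta\), and \(\bE\) is its traceless Ricci tensor.

The first two lemmas follow the usual test function method; compare \cite{CDM08}.

\begin{lemma}\label{lem:int}
We have \(\int_{B_R}u^q\leqslant CR^{2n+2-\frac{4q}{q-1}}\). In particular, \eqref{eq} has no solution if \(q<\frac{n+1}{n-1}\).
\end{lemma}

\begin{proof}
Let \(\gamma=\frac{4q}{q-1}\). Since \(P\) is symmetric and is a homogeneous polynomial of degree four in the horizontal fields,
\[\nu^2\int u^q\zeta^\gamma=\int uP(\zeta^\gamma)\leqslant CR^{-4}\int_{B_{2R}}u\zeta^{\gamma-4}\leqslant CR^{-4}\Big(\int u^q\zeta^\gamma\Big)^{\frac1q}|B_{2R}|^{1-\frac1q}.\]
This proves the estimate. Its exponent is negative when \(q<\frac{n+1}{n-1}\).
\end{proof}

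We use the fundamental solution of \(P\): there is \(c_n>0\) with \(P|\xi|^{2-2n}=c_n\delta_0\); see \cite[Section 1]{BFM13}.

\begin{lemma}\label{lem:rep}
For every \(\xi\in\HH\), we have \(u(\xi)=\frac{\nu^2}{c_n}\int_{\HH}|\eta^{-1}\xi|^{2-2n}u(\eta)^q\,\mathrm d\eta\).
\end{lemma}

\begin{proof}
Let \(K(\eta)=|\xi^{-1}\eta|^{2-2n}=|\eta^{-1}\xi|^{2-2n}\). For large \(R\), the distribution \(P(\zeta K)-c_n\delta_\xi\) is a function supported in \(B_{2R}\) and bounded by \(CR^{-2n-2}\). Pairing it with \(u\), and using Lemma \ref{lem:int} and H\"older's inequality, we get
\[\Big|\nu^2\int\zeta Ku^q-c_nu(\xi)\Big|\leqslant CR^{-2n-2}\int_{B_{2R}}u\leqslant CR^{-\frac4{q-1}}.\]
Let \(R\to\infty\). Fatou's lemma shows that \(Ku^q\) is integrable, and dominated convergence gives the formula.
\end{proof}

The next proposition expresses the curvature as a covariance. For the Euclidean scalar curvature, a computation of this kind appears in \cite{LX25}.

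\begin{proposition}\label{prop:est}
We have \(s>0\), and the Hermitian matrix \(\bC=I+\frac{\bE}{(n-1)s}\) satisfies \(0\leqslant\bC\leqslant nI\).
\end{proposition}

\begin{proof}
For \(\eta=(z',t')\) let \(\Phi^\eta(\xi)=\Phi(\eta^{-1}\xi)\) and \(f^\eta=-\log|\Phi^\eta|\). Since \(\Phi_\alpha=2\bar z_\alpha\) and \(\Phi_{\bar\alpha}=0\), left invariance gives
\[f^\eta_\alpha=-\frac{\bar z_\alpha-\bar z'_\alpha}{\Phi^\eta},\qquad f^\eta_{\alpha\bar\beta}=-\frac{\delta_{\alpha\beta}}{\Phi^\eta},\qquad\re\frac1{\Phi^\eta}=|\partial f^\eta|^2.\]
The kernel in Lemma \ref{lem:rep} is \(\mathrm e^{(n-1)f^\eta}\). Its horizontal derivatives of order at most two are locally integrable, and at infinity they are dominated by the kernel. So we may differentiate twice under the integral. Fix \(\xi\), and let \(\pi\) be the probability measure proportional to \(|\eta^{-1}\xi|^{2-2n}u(\eta)^q\,\mathrm d\eta\). We obtain
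\[f_\alpha=\int f^\eta_\alpha\,\mathrm d\pi,\qquad f_{\alpha\bar\beta}=-\delta_{\alpha\beta}\int\frac{\mathrm d\pi}{\Phi^\eta}+(n-1)\Gamma_{\alpha\bar\beta},\]
where \(\Gamma_{\alpha\bar\beta}=\int(f^\eta_\alpha-f_\alpha)\overline{(f^\eta_\beta-f_\beta)}\,\mathrm d\pi\). The matrix \(\Gamma\) is nonnegative. It is nonzero, because \(\partial f^\eta(\xi)\) is not constant in \(\eta\) and \(\pi\) has a positive density. The real part of the trace of the second formula gives
\[x=\int|\partial f^\eta|^2\,\mathrm d\pi-\frac{n-1}n\tr\Gamma=p+\frac1n\tr\Gamma.\]
Hence \(s=\frac1n\tr\Gamma>0\). The traceless part gives \(\bE=(n-1)(\Gamma-sI)\). Thus \(\bC=\Gamma/s\) is nonnegative and has trace \(n\).
\end{proof}

\section{Invariant tensors and the differential identity}\label{sec:identity}

In this section \(u\) solves \eqref{eq} with \(\frac{n+1}{n-1}\leqslant q\leqslant q_*\). Put
\[\kappa=2-\frac{(n-1)(q-1)}2\in[0,1],\qquad w=u^{\frac{q-1}2}=\mathrm e^{(2-\kappa)f}.\]
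The critical case is \(\kappa=0\), and the equation reads \(Pu=(n-1)c\,w^2u\).

Besides \(\bE\), we use the torsion tensor \(\bD=(D_{\alpha\beta})\) of Jerison-Lee \cite{JL88}, where \(D_{\alpha\beta}=f_{\alpha\beta}-2f_\alpha f_\beta\). We also use the vectors
\[D_\alpha=D_{\alpha\beta}f_{\bar\beta},\qquad E_\alpha=E_{\alpha\bar\beta}f_\beta,\qquad X=\partial h-2ha,\qquad Y=\partial\bar h,\qquad\rho=\partial s-2sa,\]
\[M=Y-2E,\qquad H=M-\rho,\qquad N=\nu\rho+M=n^2\rho+H.\]
All of them vanish for the functions \eqref{sol}. Write \(\Sigma=(n-1)|\bD|^2+(n+1)|\bE|^2\). The weighted divergence
\[\dv V=u^{-2}(u^2V_\alpha)_{,\bar\alpha}=V_{\alpha,\bar\alpha}+2(n-1)\langle V,a\rangle\]
obeys the product rule \(\dv(\psi V)=\psi\dv V+\langle V,\partial\bar\psi\rangle\).

\begin{proposition}\label{prop:invariant}
The invariant tensors satisfy
\begin{gather}
\partial p=D+E+(2p-\bar h)a,\qquad i\partial f_0=\tfrac12(Y-X)-ha,\qquad\dv a=2(n-1)p-nh,\label{rel:1}\\
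X+Y=2(D+E+\rho),\label{rel:2}\\
\dv D=|\bD|^2+\langle(n+2)M-2(n+1)\rho-2D,a\rangle,\label{rel:D}\\
\dv E=|\bE|^2-(n-1)\langle a,M\rangle,\qquad\im\dv M=0,\label{rel:E}\\
\re\dv N=nc(s^2-w^2)-\Sigma,\label{rel:N}\\
\re\dv(\bE H)=(2E-(n-1)M)\cdot H+2s|\bE|^2+\tr(\bE\bD\bD^*)-\tr\bE^3.\label{rel:H}
\end{gather}
\end{proposition}

\begin{proof}
The formulas \eqref{rel:1} follow from \(f_{\alpha\beta}=D_{\alpha\beta}+2f_\alpha f_\beta\), \(f_{\bar\beta\alpha}=E_{\alpha\bar\beta}-\bar h\delta_{\alpha\beta}\) and \(2if_0=\bar h-h\). Differentiating \(h+\bar h=2p+2s\) gives \eqref{rel:2}, which is equivalent to \(X=2D+2\rho-M\).

Commuting derivatives, we find \(f_{\alpha\bar\beta\bar\alpha}=-nh_{\bar\beta}\) and \(f_{\alpha\beta\bar\alpha}=-nh_\beta+2if_{0\beta}\). Therefore
\begin{equation}\label{bianchi}
E_{\alpha\bar\beta,\bar\alpha}=-(n-1)\overline{Y_\beta},\qquad D_{\alpha\beta,\bar\alpha}=M_\beta-(n+1)X_\beta.
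\end{equation}
Since \(\langle E,a\rangle\) is real, these give \eqref{rel:D} and the first formula of \eqref{rel:E}. The function \(Y_{\alpha,\bar\alpha}=-\frac1n(\Delta_b^2+n^2\partial_t^2)f\) is real, so
\[\im\dv Y=2(n-1)\im\langle M,a\rangle=2\im\dv E.\]
This is the second formula of \eqref{rel:E}.

To prove \eqref{rel:N}, let \(\sigma=h+(n-1)s\), \(U=X+(n-1)\rho\) and \(V=Y+(n-1)\rho\). Then
\[(\Delta_b+i\partial_t)u=-(n-1)u\sigma,\qquad\partial\sigma=U+2\sigma a,\qquad\partial\bar\sigma=V+2(n-1)sa.\]
Differentiating \(u\sigma\) twice yields
\begin{align*}
u^{-1}(u\sigma)_{\alpha\bar\alpha}&=\dv U-(n-1)\langle U,a\rangle+(n+1)\langle a,V\rangle+2\nu sp+(n+1)\sigma\big((n-1)p-nh\big),\\
u^{-1}(u\sigma)_{\bar\alpha\alpha}&=\overline{\dv V}+(n-1)\Big[\langle U+2\rho,a\rangle-\langle a,V\rangle+(\sigma+2s)\big((n+1)p-n\bar h\big)\Big].
\end{align*}
For any function \(\psi\) we have \((n-1)\psi_{\alpha\bar\alpha}+(n+1)\psi_{\bar\alpha\alpha}=2n(\Delta_b-i\partial_t)\psi\). In this combination the terms \(\langle a,V\rangle\) cancel, and the terms that contain none of \(U,V,\rho\) add up to \(-2ncs^2\). Set
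\begin{equation}\label{def:W}
W=\frac{(n-1)U+(n+1)V}2=\frac{(n-1)X+(n+1)Y}2+n(n-1)\rho=N+(n-1)D+(n+1)E.
\end{equation}
Since \(U=2D-M+(n+1)\rho\), the real part of the combination is
\begin{equation}\label{rel:W}
-\frac n{n-1}\frac{Pu}u=\re\dv W+(n-1)\big(2D-M+2(n+1)\rho\big)\cdot a-ncs^2.
\end{equation}
Insert the last expression in \eqref{def:W}, and use \eqref{rel:D} and \eqref{rel:E}. The terms that are linear in \(D,M,\rho\) cancel, and we obtain
\begin{equation}\label{formula:P}
Pu=\frac{n-1}n\,u\,\big(ncs^2-\Sigma-\re\dv N\big).
\end{equation}
This formula holds for every positive smooth \(u\). For a solution of \eqref{eq} it is \eqref{rel:N}.

Finally, \eqref{rel:1} and \eqref{rel:2} give \(i\partial f_0=H+E-D-ha\), that is,
\[H_\beta=if_{0\beta}+f_{\beta\gamma}f_{\bar\gamma}-f_{\beta\bar\gamma}f_\gamma-2pf_\beta.\]
Apply \(Z_{\bar\alpha}\) and contract with the traceless tensor \(E_{\alpha\bar\beta}\). Using \(f_{\beta\gamma\bar\alpha}=f_{\beta\bar\alpha\gamma}+2i\delta_{\alpha\gamma}f_{0\beta}\), we get
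\begin{align*}
E_{\alpha\bar\beta}H_{\beta,\bar\alpha}={}&\tfrac i2(|\bE|^2)_0+\tfrac12\big[(|\bE|^2)_\gamma f_{\bar\gamma}-(|\bE|^2)_{\bar\gamma}f_\gamma\big]+2\langle H+E-D-ha,E\rangle\\
&+\tr(\bE\bD\bD^*)+4D\cdot E+4p\langle E,a\rangle-\tr\bE^3+2h|\bE|^2\\
&-2\langle E,D+E+(2p-\bar h)a\rangle-2p|\bE|^2.
\end{align*}
The first two terms are imaginary. The real part of the others is
\[2H\cdot E+2s|\bE|^2+\tr(\bE\bD\bD^*)-\tr\bE^3.\]
By \eqref{bianchi}, \(\dv(\bE H)=E_{\alpha\bar\beta}H_{\beta,\bar\alpha}-(n-1)\langle H,M\rangle\), and \eqref{rel:H} follows.
\end{proof}

Equation \eqref{rel:N} is a second-order equation for \(s\), except for the term \(\re\dv H\). The next proposition handles this term. The device of dividing a Q-curvature equation by the scalar curvature is familiar from Gursky's work \cite{Gur99}.

\begin{proposition}[Hardy-type inequality]\label{prop:Hardy}
For every complex-valued \(\psi\in C^1_c(\HH)\),
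\[\int_{\HH}\Big[nc\,\frac{s^2-w^2}s|\psi|^2+\frac{n^2}2\big(|\partial\psi-2\psi a|^2+|\partial\bar\psi|^2\big)\Big]u^2\geqslant0.\]
\end{proposition}

\begin{proof}
Let \(\widetilde N=N+\frac{\bE H}{(n-1)s}=n^2\rho+\bC H\). We use \eqref{rel:N} and \eqref{rel:H}, together with \(\partial s=\rho+2sa\), \(\langle\bE H,a\rangle=\langle H,E\rangle\) and \(M=H+\rho\). This gives
\begin{align*}
\re\dv\widetilde N={}&nc(s^2-w^2)-\frac{|H|^2+\bC H\cdot\rho}s\\
&-\tr\big[(nI-\bC)\bD\bD^*\big]-\tr\Big[\Big(\big(n-\tfrac2{n-1}\big)I+\bC\Big)\bE^2\Big].
\end{align*}
Both traces are nonnegative, by Proposition \ref{prop:est} and \(n\geqslant2\). The same proposition gives
\[|H|^2+\bC H\cdot\rho+\widetilde N\cdot\rho=\frac{|\widetilde N|^2}{n^2}+|H|^2-\frac{|\bC H|^2}{n^2}\geqslant\frac{|\widetilde N|^2}{n^2}.\]
Put \(\Xi=|\partial\psi-2\psi a|+|\partial\bar\psi|\). Since
\[\partial\frac{|\psi|^2}s=\frac{\bar\psi(\partial\psi-2\psi a)+\psi\,\partial\bar\psi}s-\frac{|\psi|^2}{s^2}\rho,\]
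we obtain
\begin{align*}
\re\dv\Big(\frac{|\psi|^2}s\widetilde N\Big)&\leqslant nc\frac{s^2-w^2}s|\psi|^2-\frac{|\psi|^2|\widetilde N|^2}{n^2s^2}+\frac{|\psi||\widetilde N|}s\,\Xi\\
&\leqslant nc\frac{s^2-w^2}s|\psi|^2+\frac{n^2}4\Xi^2.
\end{align*}
Multiply by \(u^2\), integrate, and use \(\Xi^2\leqslant2(|\partial\psi-2\psi a|^2+|\partial\bar\psi|^2)\).
\end{proof}

We now come to the main identity. Set
\[\varphi=s-w,\qquad A=wa,\qquad B=\varphi a,\qquad\tilde\rho=\rho+\tfrac{n+4}2B,\]
so that \(\partial\varphi=\rho+2B+\kappa A\). Set also
\[b_1=2n(n+1)Y+(n-1)(n-2)X,\qquad b_2=2n(n+1)Y-(n-1)(n+4)X.\]
The quantity
\[\mathscr H=nc\,\frac{s^2-w^2}s|h|^2+\frac{n^2}2\big(|X|^2+|Y|^2\big)\]
is the bracket in Proposition \ref{prop:Hardy} for \(\psi=h\).

\begin{proposition}\label{prop:id}
The vector field
\begin{align*}
\mathscr V={}&2xN+2chB+(n-1)(n+2)\bar hD+n(n+3)hE-(n^2+3n-2)if_0M\\
&+2(n+1)\varphi W+n\nu(n+4)\varphi B
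\end{align*}
satisfies
\begin{equation}\label{identity}
\re\dv\mathscr V=\mathscr H+\mathscr Q_\kappa+\mathscr S+\mathscr T,
\end{equation}
where
\begin{align*}
\mathscr Q_\kappa={}&n(n-1)|D|^2+(n-1)(n+2)|E|^2-2(n-1)D\cdot X+\tfrac{3n-4}2|X|^2+\tfrac{3n}2|Y|^2\\
&+2n\nu|\tilde\rho|^2+\tfrac{n^2\nu(n+4)}2|B|^2+\tilde\rho\cdot b_1+\tfrac{n-2}2B\cdot b_2\\
&+\kappa\Big[2c|A|^2+A\cdot\big(\nu X+(n+1)^2Y+2n\nu\tilde\rho\big)\Big],\\
\mathscr S={}&\varphi^2\Big[nc\Big(\frac{|h|^2}s-2x\Big)+2n(n+1)c(s+w)-n^2\nu(n+4)s\Big]\\
&+\kappa w\big[2cp^2+\nu(n^2+6n+2)\varphi p\big],\\
\mathscr T={}&n(n-1)\big(x|\bD|^2-|D|^2\big)+(n-1)(n+2)\big(x|\bE|^2-|E|^2\big).
\end{align*}
\end{proposition}

\begin{proof}
Write \(\mathcal R=\rho\cdot(ha)\) and \(\mathcal M=M\cdot(ha)\). We have \(\partial x=ha+\frac12(X+Y)\) and \(2p-h=\bar h-2s\). Proposition \ref{prop:invariant}, formula \eqref{rel:W} and the product rule give
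\begin{align*}
\re\dv(xN)&=ncx(s^2-w^2)-x\Sigma+\tfrac12N\cdot(X+Y)+\nu\mathcal R+\mathcal M,\\
\re\dv(hB)&=n\varphi(|h|^2-2sx)+Y\cdot B+\kappa xwp+\mathcal R,\\
\re\dv(\bar hD)&=x|\bD|^2+D\cdot X-2(n+1)\mathcal R+(n+2)\mathcal M,\\
\re\dv(hE)&=x|\bE|^2+E\cdot Y-(n-1)\mathcal M,\\
\re\dv(-if_0M)&=\tfrac12M\cdot(Y-X)-\mathcal M,\\
\re\dv(\varphi W)&=nc\varphi^2(s+w)+W\cdot(\rho+\kappa A)+(n+1)Y\cdot B,\\
\re\dv(\varphi B)&=2(\rho+\kappa A)\cdot B+(n+2)|B|^2-ns\varphi^2.
\end{align*}
Let \(\mathscr V_1\) be the sum of the first five terms of \(\mathscr V\). In its divergence, the coefficients of \(\mathcal R\) and \(\mathcal M\) are
\[2\nu+2c-2\nu(n+2)=0,\qquad2+(n-1)(n+2)^2-n(n-1)(n+3)-(n^2+3n-2)=0.\]
In the terms paired with \(Y\) substitute \(2E+M=Y\), and in those paired with \(X\) substitute \(M=2D+2\rho-X\). The result is
\begin{align*}
\re\dv\mathscr V_1={}&(n-1)x\big(n|\bD|^2+(n+2)|\bE|^2\big)+\tfrac{(n-1)(n+4)}2|X|^2+\tfrac{n(n+3)}2|Y|^2\\
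&-(n-1)X\cdot(2D+3\rho)+Y\cdot(\nu\rho+2cB)+2nc\varphi|h|^2-2ncx\varphi^2+2c\kappa xwp.
\end{align*}
Now add the last two divergences, with \(W=\frac12\big((n-1)X+(n+1)Y\big)+n(n-1)\rho\). To arrive at \eqref{identity}, substitute \(\rho=\tilde\rho-\frac{n+4}2B\) and use
\[2\varphi=\frac{s^2-w^2}s+\frac{\varphi^2}s,\qquad xwp=wp^2+|A|^2+A\cdot B,\qquad A\cdot B=w\varphi p.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:positive}
There is \(c_0>0\) such that \(\re\dv\mathscr V\geqslant\mathscr H+c_0\mathscr G\), where
\[\mathscr G=|D|^2+|E|^2+|X|^2+|Y|^2+|\rho|^2+\varphi^2(p+s+w)+\kappa w^2p+s\big(|\bD|^2+|\bE|^2\big).\]
\end{lemma}

\begin{proof}
Since \(|D|^2\leqslant p|\bD|^2\) and \(|E|^2\leqslant p|\bE|^2\), we have \(\mathscr T\geqslant s(|\bD|^2+|\bE|^2)\). Next, \(|h|^2/s-2x\geqslant-s\). Also \(\nu(n^2+6n+2)\leqslant2(n+1)c\), so the last bracket in \(\mathscr S\) is at least \(-\frac12(n+1)^2c\varphi^2\). Hence
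\[\mathscr S\geqslant\varphi^2\Big[n\nu(n^2-n+1)s+\tfrac12(n+1)(3n-1)cw\Big].\]

Regard \(\mathscr Q_\kappa\) as a quadratic form in the vectors \(D,E,X,Y,\rho,B,A\), subject only to \eqref{rel:2}. We have \(\mathscr Q_\kappa=\kappa\mathscr Q_1+(1-\kappa)\mathscr Q_1|_{A=0}\), as well as \(|B|^2=\varphi^2p\) and \(|A|^2=w^2p\). So it suffices to prove that \(\mathscr Q_1\) is positive definite. Put
\[D'=D-\frac Xn,\qquad\rho'=\tilde\rho+\frac A2+\frac{b_1}{4n\nu},\qquad B'=B+\frac{(n-2)b_2}{2n^2\nu(n+4)},\]
and \(b_3=\frac{(n-1)(n+4)}2X+(n+1)Y\). Completing squares gives
\begin{align*}
\mathscr Q_1={}&n(n-1)|D'|^2+(n-1)(n+2)|E|^2+2n\nu|\rho'|^2+\tfrac{n^2\nu(n+4)}2|B'|^2\\
&+\tfrac{\nu(3n+4)}2|A|^2+A\cdot b_3+\alpha_1|X|^2+\alpha_2|Y|^2-\tfrac{n-2}nX\cdot Y,
\end{align*}
where
\begin{align*}
\alpha_1&=\frac{3n-4}2-\frac{n-1}n-\frac{(n-1)(n-2)^2(n+2)}{4n^2(n+1)}\geqslant\frac{5(n-2)}4,\\
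\alpha_2&=\frac{3n}2-\frac{(n+1)(n^2+2)}{(n-1)(n+4)}=\frac{(n-2)(n^2+9n+2)}{2(n-1)(n+4)}\geqslant\frac{n-2}2.
\end{align*}

\textbf{Case 1: \(n\geqslant3\).} Completing the square in \(A\) costs
\begin{align*}
\frac{|b_3|^2}{2\nu(3n+4)}&\leqslant\frac{(n-1)(n+4)^2}{4(n+1)(3n+4)}|X|^2+\frac{n+1}{(n-1)(3n+4)}|Y|^2\\
&\leqslant(n-2)\Big(\frac12|X|^2+\frac16|Y|^2\Big).
\end{align*}
Here we used \((n+4)^2\leqslant(n+1)(3n+4)\). What remains is at least
\[(n-2)\Big(\frac34|X|^2+\frac13|Y|^2-\frac13|X||Y|\Big),\]
which is positive definite.

\textbf{Case 2: \(n=2\).} Now \(\alpha_1=\frac12\), \(\alpha_2=0\), \(B'=B\) and \(b_3=3(X+Y)\). The constraint \eqref{rel:2} becomes \(Y=D'+E+\rho'-3B-\frac12A\). Therefore
\[\mathscr Q_1=\tfrac12|X|^2+2|D'|^2+4|E|^2+12|\rho'|^2+36|B|^2+\tfrac{27}2|A|^2+3A\cdot(X+D'+E+\rho'-3B).\]
This is positive definite, because \(\frac94\big(2+\frac12+\frac14+\frac1{12}+\frac9{36}\big)=\frac{111}{16}<\frac{27}2\).
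\end{proof}

\section{Integral estimates: Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Lemma \ref{lem:int} we may assume \(\frac{n+1}{n-1}\leqslant q\leqslant q_*\), and we keep the notation of Section \ref{sec:identity}. Fix \(\gamma\geqslant6\). On \(\{\zeta>0\}\) put \(\ell=(R\zeta)^{-1}\) and \(\mathrm d\mu=\zeta^\gamma u^2\,\mathrm d\xi\). Integration by parts gives, for every smooth vector field \(V\),
\begin{equation}\label{parts}
\Big|\int\ell^k\re\dv V\,\mathrm d\mu\Big|\leqslant C\int\ell^{k+1}|V|\,\mathrm d\mu,\qquad k=0,2.
\end{equation}

\begin{lemma}\label{lem:main}
We have \(\int\mathscr G\,\mathrm d\mu\leqslant C\int(\ell^2w^2+\ell^6)\,\mathrm d\mu\).
\end{lemma}

\begin{proof}
Since \(0<s\leqslant x\leqslant|h|\), we have \(|\varphi|\leqslant|h|+w\), and hence \(|\mathscr V|\leqslant C(|h|+w)\mathscr G^{\frac12}\). Proposition \ref{prop:Hardy} with \(\psi=\zeta^{\gamma/2}h\) gives
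\[-\int\mathscr H\,\mathrm d\mu\leqslant C\int\big(\ell|h|\mathscr G^{\frac12}+\ell^2|h|^2\big)\mathrm d\mu.\]
By Lemma \ref{lem:positive}, \eqref{parts} and Young's inequality,
\begin{equation}\label{int:1}
\int\mathscr G\,\mathrm d\mu\leqslant C\int\ell^2\big(|h|^2+w^2\big)\mathrm d\mu.
\end{equation}
To remove \(|h|^2\), we compute from \eqref{rel:1} that
\[\re\dv\big((5p-\bar h)a\big)=n|h|^2+(3n-5)p^2-(7n+5)ps+a\cdot(5D+5E-X).\]
As \(3n-5\geqslant1\) and \(p\leqslant|h|\), the right side is at least \(n|h|^2-Cs^2-C|h|^{\frac12}\mathscr G^{\frac12}\). By \eqref{parts} and \(s^2\leqslant2w^2+2\varphi^2\),
\[\int\ell^2|h|^2\,\mathrm d\mu\leqslant C\int\Big(\ell^2w^2+\ell^2\varphi^2+\ell^2|h|^{\frac12}\mathscr G^{\frac12}+\ell^3|h|^{\frac32}\Big)\mathrm d\mu.\]
Note that \(|\varphi|^3\leqslant\varphi^2(s+w)\leqslant\mathscr G\). So for every \(\varepsilon>0\), the last three terms are bounded by \(\varepsilon(\mathscr G+\ell^2|h|^2)+C_\varepsilon\ell^6\). All the integrals are finite because \(\gamma\geqslant6\). Taking \(\varepsilon\) small and returning to \eqref{int:1} proves the lemma.
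\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:main}]
\textbf{Case 1: \(q<q_*\).} Here \(\kappa>0\), so \(w^2p\leqslant C\mathscr G\). By \eqref{rel:1},
\[\re\dv(w^2a)=(n+2-2\kappa)w^2p-nw^2s.\]
Thus \eqref{parts} gives \(\int w^2s\,\mathrm d\mu\leqslant C\int(w^2p+\ell^2w^2)\,\mathrm d\mu\). Distinguishing whether \(s\geqslant w/2\) or not, we see that \(w^3\leqslant2w^2s+4w\varphi^2\). Lemma \ref{lem:main} and Young's inequality now yield
\[\int w^3\,\mathrm d\mu\leqslant C\int\ell^6\,\mathrm d\mu.\]
Choose \(\gamma=6+\frac8{q-1}\). Then \(u^2w^3=u^{\frac{3q+1}2}\) and \(C\ell^6u^2\leqslant\frac12u^{\frac{3q+1}2}+C'\ell^\gamma\), so
\[\int_{B_R}u^{\frac{3q+1}2}\leqslant CR^{2n+2-\gamma}.\]
Since \(q<q_*\), we have \(\gamma>2n+4\). Letting \(R\to\infty\) contradicts \(u>0\).

\textbf{Case 2: \(q=q_*\).} Take \(\gamma=6\). We have \(u^2w^2=u^{q+1}\) and \(R^{-4}u^2\leqslant u^{q+1}+R^{-2n-2}\). Lemma \ref{lem:main} therefore gives
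\[\int_{B_R}u^2\mathscr G\leqslant CR^{-2}\Big(1+\int_{B_{2R}}u^{\frac{2n+2}{n-1}}\Big).\]
By \eqref{cond}, \(\mathscr G\equiv0\). Hence \(s=w=\mathrm e^{2f}\), \(\bD=\bE=0\) and \(X=Y=0\).

Since \(\re h>0\), we may set \(\Psi=1/h\). From \(Y=0\) and \(X=0\) we get \(\Psi_{\bar\alpha}=0\) and \(\Psi_\alpha=-2\Psi f_\alpha\). Then \(\bD=\bE=0\) gives \(\Psi_{\alpha\beta}=0\) and \(\Psi_{\alpha\bar\beta}=2\delta_{\alpha\beta}\). A function annihilated by all horizontal fields is constant. Applying this twice, we find \(\Psi_\alpha=2\bar z_\alpha+b_\alpha\) and \(\Psi=\Phi+b\cdot z+\lambda\) for constants \(b\) and \(\lambda\). Finally,
\[\mathrm e^{2f}=\re h-p=\frac{\re\Psi-\frac14|\partial\Psi|^2}{|\Psi|^2}=\frac{\re\lambda-\frac14|b|^2}{|\Psi|^2},\]
which is \eqref{sol}.

Conversely, for \eqref{sol} one has \(h=1/\Psi\), \(s=\mathrm e^{2f}\), \(\bD=\bE=0\) and \(N=0\). So \eqref{formula:P} gives \(Pu=\nu^2u^{q_*}\).
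\end{proof}

\section{Constant Q-curvature on the CR sphere: Proof of Theorem \ref{thm:sphere}}\label{sec:sphere}

We use two standard facts; see \cite{JL88,BFM13}. First, the Cayley transform identifies \(\mathbb S^{2n+1}\) minus a point with \(\HH\), and carries \(\theta_c\) to a constant multiple of \(|\Phi+1|^{-2}\Theta\). Second, left translations and dilations of \(\HH\) extend to CR automorphisms of the sphere. The pullback of \(\theta_c\) by any CR automorphism has the form \((1-|y|^2)|1-\langle\,\cdot\,,y\rangle|^{-2}\theta_c\), with \(y\) in the open unit ball of \(\mathbb C^{n+1}\).

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:sphere}]
By \eqref{covariance} and the last statement of Theorem \ref{thm:main}, \(\mathrm Q_{\theta_c}\) is a positive constant. This proves the ``if'' part.

Suppose that \(\mathrm Q_\theta\) is constant. By \eqref{covariance} and self-adjointness,
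\[\mathrm Q_\theta\int_{\mathbb S^{2n+1}}v^{q_*}=\int_{\mathbb S^{2n+1}}P_{\theta_c}v=\mathrm Q_{\theta_c}\int_{\mathbb S^{2n+1}}v>0.\]
After rescaling we may therefore assume \(\mathrm Q_\theta=\nu^2\). On \(\HH\) write \(\theta=u^{\frac2{n-1}}\Theta\). Then \(u\) solves \eqref{eq} with \(q=q_*\). The integral \(\int_{\HH}u^{\frac{2n+2}{n-1}}\) is a constant multiple of the volume of \(\theta\), so it is finite. By Theorem \ref{thm:main}, \(u\) has the form \eqref{sol}. Every such function is obtained from \(|\Phi+1|^{1-n}\) by a dilation and a left translation. Hence \(\theta\) is a constant multiple of the pullback of \(\theta_c\) by a CR automorphism.

In particular \(v=C|1-\langle\,\cdot\,,y\rangle|^{1-n}\) with \(|y|<1\). If \(y\neq0\), then \(y/|y|\) is the unique maximum point of \(v\), and it is fixed by every unitary map that preserves \(\theta\). This is impossible for a nontrivial group acting freely. In that case \(y=0\), and \(v\) is constant.
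\end{proof}

\end{document}
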